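\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newcommand{\F}[1]{\mathbb{F}_{#1}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\title{Free-by-free groups with and without the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every semidirect product $\F{n}\rtimes\F{k}$ with polynomially growing monodromy has the Haagerup property. This answers a folklore question recorded by Gautero. Contrary to a published statement, the Formanek--Procesi groups, which belong to this class, act properly on no CAT(0) cube complex. The growth assumption cannot be dropped: for each $n\geq4$, some $\F{n}\rtimes\F{2}$ fails the Haagerup property. Finally, the Burau image of the braid group $B_4$ has the Haagerup property. Granting the recently announced faithfulness of this representation, so do $B_4$, $\Aut(\F{2})$ and every $\F{2}\rtimes\F{k}$.
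\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the following property, which Haagerup \cite{H79} established for the free groups $\F{n}$.

\begin{defi}[see \cite{CCJJV}]
A function $\psi\colon G\to\mathbb{R}$ on a group $G$ is \emph{conditionally negative definite} if $\psi(1)=0$, $\psi(g^{-1})=\psi(g)$, and
$$\sum_{i,j}\lambda_i\lambda_j\psi(g_i^{-1}g_j)\leq0$$
for all finite families $g_i\in G$, $\lambda_i\in\mathbb{R}$ with $\sum_i\lambda_i=0$. A countable group \emph{has the Haagerup property}, or is \emph{a-T-menable}, if it carries such a function which is \emph{proper}, meaning that every set $\{\psi\leq R\}$ is finite.
\end{defi}

The property survives extensions with amenable quotient \cite{Jol}, so it holds for $\F{n}\rtimes\mz$. It does not survive extensions with free quotient, as the subgroups $\mz^2\rtimes\F{k}$ of $\mz^2\rtimes\mathrm{SL}_2(\mz)$ show \cite{Burger}. The study of the groups $\F{n}\rtimes\F{k}$ was taken up by Gautero \cite{G1}, starting from the non-linear examples of \cite{FP}.

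\begin{defi}
For $n\geq2$, the \emph{$n$-th Formanek--Procesi group} is
$$\F{n+1}\rtimes\F{n}=\langle x_1,\dots,x_n,y,t_1,\dots,t_n \;;\; t_j^{-1}x_it_j=x_i,\ t_j^{-1}yt_j=yx_j\rangle.$$
\end{defi}

The main theorem of \cite{G1} states that this group acts properly on a CAT(0) cube complex of dimension $2n+2$, and is therefore a-T-menable. The preprint \cite{G2} states a generalization to monodromies which satisfy two combinatorial conditions (``tied'' and ``one-sided''). Two questions are left open in these papers.

\medskip
\noindent\emph{Question A} (folklore, see \cite{G1}). Is $\F{n}\rtimes\F{k}$ a-T-menable whenever the monodromy consists of polynomially growing outer automorphisms?

\smallskip
\noindent\emph{Question B} (see \cite{G2}). Is every free-by-free group a-T-menable?
\medskip

Here $\phi\in\Out(\F{n})$ \emph{grows polynomially} if, for each $g\in\F{n}$, the cyclically reduced length of $\phi^m(g)$ is bounded by a polynomial in $m$. Our main result answers Question A positively. The quotient need not be free, nor the extension split, nor the monodromy injective.

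\begin{theo}\label{poly}
Let $1\to\F{n}\to G\to Q\to1$ be exact, with $n\geq2$ and $Q$ a countable a-T-menable group. If every element of the image of $Q$ in $\Out(\F{n})$ grows polynomially, then $G$ is a-T-menable.
\end{theo}

In particular the Formanek--Procesi groups are a-T-menable. This does need a new proof, because the cubical statement of \cite{G1} is incorrect.

\begin{theo}\label{nocube}
Each Formanek--Procesi group contains an element of infinite order which has bounded orbits in any given action on a space with walls, or on a CAT(0) cube complex by cubical automorphisms. The element depends on the action. In particular no such action is proper, in finite or infinite dimension.
\end{theo}

Remark \ref{gap} locates the gap in \cite{G1}. The statement of \cite{G2} is affected too, insofar as it covers these groups. We use no result of either paper.

Next we remove the growth assumption. The answer to Question B is negative.

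\begin{theo}\label{general}
Let $1\to\F{n}\to G\to Q\to1$ be exact, with $n\geq2$ and $Q$ a countable a-T-menable group.
\begin{enumerate}
\item The group $G$ is a-T-menable if and only if its image in $\Aut(\F{n})$ is.
\item For every $n\geq4$ there is a semidirect product $\F{n}\rtimes\F{2}$ which is not a-T-menable. For $n\geq6$ the monodromy $\F{2}\to\Out(\F{n})$ can be chosen injective.
\end{enumerate}
\end{theo}

Item (2) relies on Property (T) for $\Aut(\F{n})$, whose known proofs are computer-assisted \cite{KNO,KKN,Nit}. For a fibre of rank two we are led to the four-strand braid group.

\begin{theo}\label{burau}
The image of $B_4$ under the Burau representation is a-T-menable.
\end{theo}

In a recent preprint, Bharathram, Birman and Brendle \cite{BBB} announce that this representation is faithful. The following corollary is the only statement below which depends on their work.

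\begin{coro}\label{ranktwo}
Assume that the Burau representation of $B_4$ is faithful. Then $B_4$ and $\Aut(\F{2})$ are a-T-menable, and so is every countable group with a normal subgroup $\F{2}$ and an a-T-menable quotient. This includes every $\F{2}\rtimes\F{k}$.
\end{coro}

We do not decide Question B for a fibre of rank three; see Remark \ref{three}.

Let us outline the proof of Theorem \ref{poly}. The Kolchin theorem of Bestvina, Feighn and Handel reduces it, as foreseen in \cite{G1}, to triangular automorphisms. Adding a letter to the triangular basis amounts to forming a certain HNN extension of $H^3$, where $H$ is the group of the previous step. We map this extension to an a-T-menable group similar to a wreath product. The stable letter has several possible images, and we choose one at random on each edge of the Bass--Serre tree. Averaging over the choices gives a proper function.

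\section{Preliminaries}

\subsection{The Haagerup property}

We use the following standard facts; see \cite{CCJJV}, in particular Chapters 2 and 6.

Conditionally negative definite functions are non-negative. They are stable under sums, integrals and pull-backs by homomorphisms. Examples are $g\mapsto\|b(g)\|^2$ for a $1$-cocycle $b$ of an orthogonal or unitary representation, and $g\mapsto d(o,go)$ for an isometric action on a tree or on a complex hyperbolic space. The last example is due to Faraut and Harzallah \cite{FH}.

A countable group is a-T-menable if and only if the constant function $1$ is a pointwise limit of normalized positive definite functions which vanish at infinity. Among countable groups, the property passes to subgroups, finite direct products, increasing unions, overgroups of finite index, and extensions with amenable quotient. An infinite group with Property (T) is not a-T-menable.

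\begin{lemma}\label{embed}
Let $1\to\F{n}\to G\to Q\to1$ be exact, with $n\geq2$ and $Q$ a-T-menable. If the image of $G$ in $\Aut(\F{n})$ is a-T-menable, then so is $G$.
\end{lemma}

\begin{proof}
The kernel of $G\to Q\times\Aut(\F{n})$ is the centre of $\F{n}$, which is trivial.
\end{proof}

\subsection{Polynomially growing subgroups}

A \emph{filtered graph} is a finite connected graph $X$ with ordered oriented edges $E_1,\dots,E_K$. A homotopy equivalence $f$ of $X$ is \emph{upper triangular} if $f(E_i)=v_iE_iu_i$ for each $i$, where $u_i,v_i$ are closed paths in $E_1\cup\dots\cup E_{i-1}$. These maps fix the vertices. Up to homotopy relative to the vertices, they form a group $\mathcal{Q}(X)$.

\begin{theorem}[{\cite[Corollary 5.7.6]{BFH1}, \cite[Theorem 1.1]{BFH2}}]\label{kolchin}
Let $\Gamma\leq\Out(\F{n})$ be finitely generated and consist of polynomially growing elements. There are a finite index subgroup $\Gamma_0\leq\Gamma$ and a filtered graph $X$, with $\pi_1(X)$ identified with $\F{n}$, such that $\Gamma_0$ lifts to a subgroup of $\mathcal{Q}(X)$.
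\end{theorem}

\section{An HNN extension}

\subsection{Definition and normal form}

\begin{definition}
For a countable group $H$ we set
$$P(H)=\langle H^3,\,y \;;\; y^{-1}(a,a,b)\,y=(a,b,b)\text{ for all }a,b\in H\rangle.$$
\end{definition}

The goal of this section is the following statement.

\begin{proposition}\label{hnn}
If $H$ is a-T-menable, then so is $P(H)$.
\end{proposition}

Write $C=\{(a,a,b)\}$ and $C'=\{(a,b,b)\}$ for the associated subgroups, and put $m(b)=(1,b,1)$. Let $T$ be the Bass--Serre tree, $o$ the vertex with stabilizer $H^3$, and $e$ the edge from $o$ to $yo$. The stabilizer of $e$ is $C$.

\begin{lemma}\label{normal}
Let $g\in P(H)$ and $k=d(o,go)$. There are $\epsilon_i=\pm1$ and $b_i,u,v\in H$ with
\begin{equation}\label{nf}
g=m(b_0)\,y^{\epsilon_1}\,m(b_1)\cdots m(b_{k-1})\,y^{\epsilon_k}\,(u,b_k,v).
\end{equation}
\end{lemma}

\begin{proof}
Take a reduced expression of $g$. It has $k$ stable letters. We have $H^3=m(H)C=m(H)C'$, together with $Cy=yC'$ and $C'y^{-1}=y^{-1}C$. So, working from left to right, we can move a factor in $C$ or $C'$ across each stable letter and leave an element of $m(H)$ behind.
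\end{proof}

Let $g_i$ be the prefix of \eqref{nf} which precedes $y^{\epsilon_i}$. Put $e_i=g_ie$ if $\epsilon_i=1$, and $e_i=g_iy^{-1}e$ if $\epsilon_i=-1$. The edges $e_1,\dots,e_k$ form a path of length $d(o,go)$ from $o$ to $go$. Hence they are pairwise distinct.

\subsection{A cocycle}

Let $D$ be the group of functions $\mz\to H$ which are constant near $-\infty$ and constant near $+\infty$. Let $W$ be the group of permutations of $\mz$ which agree with a translation outside a finite set. We form the countable group $L=D\rtimes W$, where $wfw^{-1}=f\circ w^{-1}$.

\begin{lemma}\label{L}
If $H$ is a-T-menable, then so is $L$.
\end{lemma}

\begin{proof}
The group $D$ is an increasing union of finite powers of $H$. The group $W$ is (locally finite)-by-$\mz$, hence amenable.
\end{proof}

Define a homomorphism $\iota\colon H^3\to D$ as follows: $\iota(a,b,c)$ takes the value $a$ on the negative integers, $b$ at $0$, and $c$ on the positive integers. Define $w_1,w_2\in W$ by $w_1(p)=p+1$ and
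$$w_2(-2)=0,\quad w_2(-1)=-1,\quad w_2(0)=2,\quad w_2(1)=1,\quad w_2(p)=p+1\text{ otherwise}.$$
Both send $\{p<0\}$ onto $\{p\leq0\}$, so that
\begin{equation}\label{rel}
w_j^{-1}\,\iota(a,a,b)\,w_j=\iota(a,b,b)\qquad(j=1,2).
\end{equation}
Moreover $w_1(0)\neq w_2(0)$ and $w_1^{-1}(0)\neq w_2^{-1}(0)$. Therefore
\begin{equation}\label{avoid}
\text{for all }p\in\mz\text{ and }\epsilon=\pm1,\text{ there is }j\text{ with }w_j^{\epsilon}(p)\neq0.
\end{equation}

Let $\Omega$ be the set of maps from the edges of $T$ to $\{w_1,w_2\}$, with the product of the uniform probability measures. The group $P(H)$ acts by $(g\omega)(e')=\omega(g^{-1}e')$ and preserves the measure.

\begin{lemma}\label{cocycle}
There is a map $c\colon P(H)\times\Omega\to L$ such that $c(gh,\omega)=c(g,\omega)\,c(h,g^{-1}\omega)$ and, for $g$ as in \eqref{nf},
\begin{equation}\label{formula}
c(g,\omega)=\iota(m(b_0))\;\omega(e_1)^{\epsilon_1}\;\iota(m(b_1))\cdots\omega(e_k)^{\epsilon_k}\;\iota(u,b_k,v).
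\end{equation}
\end{lemma}

\begin{proof}
A map which satisfies the first identity is the same as a homomorphic section of $L^\Omega\rtimes P(H)\to P(H)$. It can thus be defined on generators. Put $c(h,\omega)=\iota(h)$ for $h\in H^3$, and $c(y,\omega)=\omega(e)$. Since $C$ fixes $e$, the two sides of the relation $(a,a,b)y=y(a,b,b)$ receive the values
$$\iota(a,a,b)\,\omega(e)\qquad\text{and}\qquad\omega(e)\,\iota(a,b,b).$$
They agree by \eqref{rel}, so $c$ is well defined. The first identity gives $c(y^{-1},\omega)=\omega(y^{-1}e)^{-1}$, and then \eqref{formula}.
\end{proof}

\subsection{A proper function}

\begin{proof}[Proof of Proposition \ref{hnn}]
By Lemma \ref{L} there is a proper conditionally negative definite function $\psi$ on $L$. Set
$$\Psi(g)=d(o,go)+\int_\Omega\psi(c(g,\omega))\,d\omega.$$
By \eqref{formula} the integrand depends on finitely many coordinates, so $\Psi$ is finite. Since $c(g,\omega)^{-1}c(h,\omega)=c(g^{-1}h,g^{-1}\omega)$ and the measure is invariant,
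$$\int_\Omega\psi(c(g^{-1}h,\omega))\,d\omega=\int_\Omega\psi\big(c(g,\omega)^{-1}c(h,\omega)\big)\,d\omega.$$
Hence $\Psi$ is conditionally negative definite. It remains to show that it is proper.

Fix $R$, and let $g$ be as in \eqref{nf} with $\Psi(g)\leq R$. Then $k\leq R$. Each choice of $\omega(e_1),\dots,\omega(e_k)$ has probability $2^{-k}$, so $\psi(c(g,\omega))\leq2^RR$ for \emph{every} $\omega$. Let $f_\omega\in D$ be the $D$-component of $c(g,\omega)$. The set $\{\psi\leq2^RR\}$ is finite, and an element of $D$ takes finitely many values. So all the $f_\omega$ take their values in a finite set $V\subset H$ which depends only on $R$.

\begin{claim}\label{read}
The elements $u,v,b_k$ lie in $V$, and $b_i\in VV^{-1}$ for $i<k$.
\end{claim}

\begin{proof}
Given $\omega$ and $p_0\in\mz$, put $p_j=\omega(e_j)^{-\epsilon_j}(p_{j-1})$ for $1\leq j\leq k$. Formula \eqref{formula} gives
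$$f_\omega(p_0)=\iota(m(b_0))(p_0)\cdots\iota(m(b_{k-1}))(p_{k-1})\cdot\iota(u,b_k,v)(p_k).$$
For $j<k$, the factor of index $j$ is $b_j$ if $p_j=0$, and is $1$ otherwise. Letting $p_0$ tend to $-\infty$ and to $+\infty$, we find $u,v\in V$.

Now fix $i\in\{0,\dots,k\}$ and start from $p_i=0$. By \eqref{avoid} we can choose $\omega(e_{i+1}),\dots,\omega(e_k)$ one after the other so that $p_{i+1},\dots,p_k$ are non-zero. In the same way we can choose $\omega(e_i),\dots,\omega(e_1)$ so that $p_{i-1},\dots,p_0$ are non-zero. These choices are compatible because the edges $e_j$ are distinct. For the resulting $\omega$ and $p_0$, the value $f_\omega(p_0)$ is $b_k$ if $i=k$, and is $b_iu$ or $b_iv$ if $i<k$.
\end{proof}

Since $k\leq R$, Claim \ref{read} leaves finitely many possibilities for the expression \eqref{nf}. Hence $\Psi$ is proper.
\end{proof}

\section{The Haagerup property in polynomial growth}

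Let $N$ be a countable group and $\Gamma\leq\Aut(N)$ a countable subgroup. We denote by $\Gamma^+$ the group of automorphisms of $N*\langle y\rangle$ which restrict to an element of $\Gamma$ on $N$ and send $y$ into $NyN$.

\begin{proposition}\label{step}
The group $(N*\langle y\rangle)\rtimes\Gamma^+$ embeds in $P(N\rtimes\Gamma)$. In particular it is a-T-menable if $N\rtimes\Gamma$ is.
\end{proposition}

\begin{proof}
Put $H=N\rtimes\Gamma$. The subgroup $m(N)$ meets $C$ and $C'$ trivially. By Britton's lemma, $N^+=\langle m(N),y\rangle$ is the free product $m(N)*\langle y\rangle$, and $N^+\cap H^3=m(N)$.

For $h=(h_-,h_0,h_+)\in H^3$ we have
$$hy=m(h_0h_-^{-1})\,(h_-,h_-,h_+)\,y=m(h_0h_-^{-1})\,y\,(h_-,h_+,h_+)=m(h_0h_-^{-1})\,y\,m(h_+h_0^{-1})\,h.$$
Consider the subgroup $B=\{(u\gamma,\gamma,v\gamma)\;;\;u,v\in N,\ \gamma\in\Gamma\}$ of $H^3$. By the above, conjugation by $(u\gamma,\gamma,v\gamma)$ acts as
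$$m(x)\mapsto m(\gamma(x))\quad(x\in N),\qquad y\mapsto m(u)^{-1}\,y\,m(v).$$
So $B$ normalizes $N^+$ and maps onto $\Gamma^+$. This map is injective, since the automorphism determines $\gamma$, $u$ and $v$. Finally $B\cap N^+=B\cap m(N)$ is trivial. Thus $N^+B\cong(N*\langle y\rangle)\rtimes\Gamma^+$. The last assertion follows from Proposition \ref{hnn}.
\end{proof}

Let $U_K$ be the group of all automorphisms of $\F{K}=\langle E_1,\dots,E_K\rangle$ of the form $E_i\mapsto v_iE_iu_i$, with $u_i,v_i\in\langle E_1,\dots,E_{i-1}\rangle$.

\begin{corollary}\label{triangular}
For every $K$, the group $\F{K}\rtimes U_K$ is a-T-menable.
\end{corollary}

\begin{proof}
It is trivial for $K=0$, and $U_{K+1}=U_K^+$. Apply Proposition \ref{step} inductively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
Let $\Gamma$ be the image of $Q$ in $\Out(\F{n})$ and $\widehat\Gamma$ its preimage in $\Aut(\F{n})$. By Lemma \ref{embed} it suffices to prove that $\widehat\Gamma$ is a-T-menable. The property passes to increasing unions and to overgroups of finite index. By Theorem \ref{kolchin} we may therefore assume that $\Gamma$ lifts to $\mathcal{Q}(X)$, for a filtered graph $X$ with $K$ edges. The lift fixes a vertex $x$, so it acts on $\F{n}=\pi_1(X,x)$, and $\widehat\Gamma\cong\F{n}\rtimes\Gamma$.

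Identify all the vertices of $X$ to one point. The result is a rose with fundamental group $\F{K}$. A reduced edge-path of $X$ reads a reduced word in the $E_i$, so $\F{n}\to\F{K}$ is injective. Upper triangular maps descend to the rose. This gives a homomorphism $\Gamma\to U_K$ for which $\F{n}\to\F{K}$ is equivariant. It is injective, because $\Gamma$ acts faithfully on $\F{n}$. Hence $\widehat\Gamma$ embeds in $\F{K}\rtimes U_K$, and Corollary \ref{triangular} concludes.
\end{proof}

\section{Walls and cube complexes}

A \emph{space with walls} \cite{HP} is a set with a family of partitions into two sides, such that only finitely many of them separate two given points. Their number is the \emph{wall distance}. The vertex set of a CAT(0) cube complex is an example: the walls are the hyperplanes, and the wall distance is the combinatorial distance. So it is enough to prove Theorem \ref{nocube} for spaces with walls.

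The proof compares translation lengths of conjugate elements, in the spirit of Gersten's argument \cite{Ger}. The description of translation lengths that we now recall is standard; see \cite{Hag,Cor}.

\subsection{Essential orbits}

Let a group $G$ act on a space with walls. Let $Z$ be the $G$-set of sides of walls, and $S\subset Z$ the set of sides containing a base point $o$. Then $|S\triangle gS|$ is twice the wall distance from $o$ to $go$, and so is finite.

An infinite $\langle g\rangle$-orbit $\{g^kz\}_{k\in\mz}$ in $Z$ is \emph{essential} if one of its two ends is eventually in $S$ and the other is eventually outside $S$. Let $\ell(g)$ be the number of essential orbits of $g$, and $\mathcal{E}(g)$ their union.

Since $S\triangle gS$ is finite, only finitely many $\langle g\rangle$-orbits meet both $S$ and its complement. Along each of them, membership in $S$ changes finitely many times. Hence $\ell(g)$ is finite and
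\begin{equation}\label{growth}
|S\triangle g^kS|=\ell(g)\,|k|+O(1).
\end{equation}
Essential orbits are unchanged when $S$ is modified by a finite set. Therefore each $h\in G$ carries the essential orbits of $g$ to those of $hgh^{-1}$. In particular $\ell$ is invariant under conjugation.

\begin{lemma}\label{additive}
Let $A,B\leq G$ be finitely generated subgroups which commute with each other. There are finite index subgroups $A_0\leq A$ and $B_0\leq B$ such that
$$\ell(ab)\geq\ell(a)+\ell(b)\qquad\text{for all }a\in[A_0,A_0],\ b\in[B_0,B_0].$$
\end{lemma}

\begin{proof}
We begin by finding $B_0$.

\begin{claim}\label{fix}
There is a finite index subgroup $B_0\leq B$ such that $[B_0,B_0]$ fixes $\mathcal{E}(a)$ pointwise for every $a\in A$.
\end{claim}

\begin{proof}
An $A$-orbit which meets both $S$ and its complement meets $S\triangle sS$, for some $s$ in a fixed finite symmetric generating set of $A$. So there are finitely many such orbits. Hence $\bigcup_{a\in A}\mathcal{E}(a)$ is contained in a finite union $Az_1\cup\dots\cup Az_r$, with $z_i\in\mathcal{E}(a_i)$ and $a_i\in A$.

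The group $B$ commutes with $a_i$, so it permutes the finitely many essential orbits of $a_i$. The stabilizer $B_i$ of $\langle a_i\rangle z_i$ thus has finite index in $B$. It acts on this copy of $\mz$ by translations, again because it commutes with $a_i$. So $[B_i,B_i]$ fixes $z_i$, and therefore every point of $Az_i$. Take $B_0=\bigcap_iB_i$.
\end{proof}

Define $A_0$ symmetrically, and let $a,b$ be as in the statement. Then $b$ fixes $\mathcal{E}(a)$ pointwise and $a$ fixes $\mathcal{E}(b)$ pointwise. Since $a$ has no fixed point in $\mathcal{E}(a)$, these two sets are disjoint. The element $ab$ acts as $a$ on the first and as $b$ on the second. So the essential orbits of $a$ and those of $b$ are distinct essential orbits of $ab$.
\end{proof}

\subsection{The Formanek--Procesi groups}

\begin{proof}[Proof of Theorem \ref{nocube}]
Let $A=\langle t_1,t_2\rangle$ and $B=\langle x_1,x_2\rangle$. These are commuting free groups. Define isomorphisms $\alpha\colon\F{2}\to A$ and $\beta\colon\F{2}\to B$ by sending the $j$-th generator to $t_j$ and to $x_j^{-1}$ respectively. The relation $t_j^{-1}yt_j=yx_j$ can be written $y^{-1}t_jy=t_jx_j^{-1}$. Hence
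$$y^{-1}\alpha(w)\,y=\alpha(w)\beta(w)\qquad\text{for all }w\in\F{2}.$$
Given an action on a space with walls, take $A_0,B_0$ from Lemma \ref{additive}. The subgroup $F=\alpha^{-1}(A_0)\cap\beta^{-1}(B_0)$ has finite index in $\F{2}$, so there is $w\neq1$ in $[F,F]$. Then
$$\ell(\alpha(w))=\ell(\alpha(w)\beta(w))\geq\ell(\alpha(w))+\ell(\beta(w)).$$
Thus $\ell(\beta(w))=0$. By \eqref{growth} the element $\beta(w)$, which has infinite order, has bounded orbits.
\end{proof}

\begin{remark}\label{gap}
The proof of properness in \cite{G1} (Section 4 of the arXiv version) asserts that the ``vertizontal'' walls met along the successive syllables of a word in $x_1,x_2$ are all distinct. However, the wall stabilizer denoted there by $H_1$ contains $x_2$ and $x_1t_1^{-1}$. It therefore contains $x_1x_2x_1^{-1}$, and the third syllable of this word crosses back a wall crossed by the first.
\end{remark}

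\section{Arbitrary monodromy}

The Haagerup property does not pass to quotients in general. We show that it passes to the quotient by the centralizer of a finitely generated normal subgroup. For semidirect products with an abelian normal subgroup, a result of this kind is due to Chifan and Ioana \cite[Theorem 3.1]{CI}. In the non-abelian case we use the standard form of a von Neumann algebra.

\begin{theorem}[\cite{H75}]\label{standard}
For every von Neumann algebra $M$, there are a unitary representation $u$ of $\Aut(M)$ and a map $\phi\mapsto\xi_\phi$, from the normal states of $M$ to unit vectors of this representation, such that
$$u_\alpha\xi_\phi=\xi_{\phi\circ\alpha^{-1}},\qquad\|\xi_\phi-\xi_{\phi'}\|^2\leq\|\phi-\phi'\|\leq2\|\xi_\phi-\xi_{\phi'}\|.$$
\end{theorem}

\begin{proposition}\label{quotient}
Let $G$ be a countable a-T-menable group and $N$ a finitely generated normal subgroup. Then the image $\overline G$ of $G$ in $\Aut(N)$ is a-T-menable.
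\end{proposition}

\begin{proof}
Let $M$ be the bidual of the full $C^*$-algebra of $N$. The group $\Aut(N)$ acts on $M$. The normal states of $M$ are the normalized positive definite functions on $N$, and $|\phi(x)-\phi'(x)|\leq\|\phi-\phi'\|$ for $x\in N$.

Choose normalized positive definite functions $g\mapsto\langle\pi_k(g)\eta_k,\eta_k\rangle$ on $G$ which vanish at infinity and tend to $1$ pointwise. Let $\phi_k$ be their restrictions to $N$. With $u$ and $\xi$ as in Theorem \ref{standard}, the functions
$$\psi_k(\alpha)=\|u_\alpha\xi_{\phi_k}-\xi_{\phi_k}\|^2$$
are conditionally negative definite on $\overline G$.

Let $\alpha\in\overline G$ be the conjugation $x\mapsto gxg^{-1}$. Then $\phi_k\circ\alpha^{-1}$ is the state defined by the vector $\pi_k(g)\eta_k$. Hence
$$\psi_k(\alpha)\leq\|\phi_k\circ\alpha^{-1}-\phi_k\|\leq2\|\pi_k(g)\eta_k-\eta_k\|\longrightarrow0.$$
Let $\Sigma$ be a finite generating set of $N$. After passing to a subsequence, we may assume that $|\phi_k|\geq3/4$ on $\Sigma$ for all $k$, and that $\Psi=\sum_kk\psi_k$ converges at every point of $\overline G$.

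Fix $R>0$ and an integer $k\geq64R$. If $\Psi(\alpha)\leq R$, then $\psi_k(\alpha)\leq1/64$, so that $\|\phi_k\circ\alpha^{-1}-\phi_k\|\leq1/4$. Thus $\alpha^{-1}$ sends $\Sigma$ into the finite set $\{|\phi_k|\geq1/2\}$. Only finitely many automorphisms do so. Hence $\Psi$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Item (1) follows from Lemma \ref{embed} and Proposition \ref{quotient}.

For $n\geq4$ the infinite group $\Aut(\F{n})$ has Property (T): see \cite{Nit} for $n=4$, \cite{KNO} for $n=5$ and \cite{KKN} for $n\geq6$. It is generated by two elements \cite{Neu}. Choose an epimorphism $\F{2}\to\Aut(\F{n})$. By Item (1), the corresponding group $\F{n}\rtimes\F{2}$ is not a-T-menable.

For $n\geq6$ write $\F{n}=\F{n-2}*\langle a,b\rangle$. Let $\F{2}$ act on the first factor through an epimorphism onto $\Aut(\F{n-2})$. Let its two generators act on the second factor by $(a,b)\mapsto(ab^2,b)$ and $(a,b)\mapsto(a,ba^2)$. The action on the abelianization of $\langle a,b\rangle$ is the classical faithful representation of $\F{2}$ in $\mathrm{SL}_2(\mz)$. So $\F{2}\to\Out(\F{n})$ is injective. The semidirect product contains $\F{n-2}\rtimes\F{2}$, which is not a-T-menable.
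\end{proof}

\section{The fibre of rank two}

Let $\Lambda=\mz[s,s^{-1}]$. We regard matrices over $\Lambda$ as functions on the unit circle $\mathbb{T}$, which carries its Haar probability measure. The symbol $\|\cdot\|$ denotes the operator norm of a complex matrix.

We shall obtain properness by using many specializations of $s$ at once, as Guentner, Higson and Weinberger \cite{GHW} do with the places of a field for subgroups of $\mathrm{GL}_2$. In dimension three, the valuations of $\mathbb{Q}(s)$ at $0$ and $\infty$ lead to buildings of higher rank and cannot be used. We replace them with the logarithmic derivative, a classical cocycle from the representation theory of current groups.

\begin{proposition}\label{unitary}
Let $J$ be a $3\times3$ matrix over $\Lambda$ which is Hermitian at every point of $\mathbb{T}$ and positive definite at $1$. Then the group
$$\mathcal{U}=\{M\in\mathrm{GL}_3(\Lambda)\;;\;M(z)^*J(z)M(z)=J(z)\text{ for all }z\in\mathbb{T}\}$$
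is a-T-menable.
\end{proposition}

\begin{proof}
The Laurent polynomial $\det J$ is non-zero. Outside its finitely many zeros on $\mathbb{T}$, put
$$\varepsilon=J\,|J|^{-1},\qquad\widetilde M=|J|^{1/2}M\,|J|^{-1/2},\qquad\kappa=\tfrac12\log\big(\|J\|\,\|J^{-1}\|\big).$$
The function $\kappa$ is non-negative. It is integrable because $\log|\det J|$ is. The matrix $\varepsilon(z)$ is a Hermitian involution, and $\widetilde M^*\varepsilon\widetilde M=\varepsilon$ for $M\in\mathcal{U}$. Thus $M\mapsto\widetilde M(z)$ is a homomorphism to a unitary conjugate of $\mathrm{U}(3)$ or of $\mathrm{U}(2,1)$.

On $\mathrm{U}(3)$ the function $g\mapsto\log\|g\|$ is zero. On $\mathrm{U}(2,1)$, the Cartan decomposition shows that it is a positive multiple of $d(o,go)$, where $o$ is the base point of the complex hyperbolic plane. In both cases it is conditionally negative definite. Hence so is
$$\psi_1(M)=\int_{\mathbb{T}}\log\|\widetilde M\|.$$
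The numbers $\log\|M\|$ and $\log\|\widetilde M\|$ differ by at most $\kappa$. So $\psi_1$ is finite, and
\begin{equation}\label{mahler}
\int_{\mathbb{T}}\log^+\|M\|\leq\psi_1(M)+\int_{\mathbb{T}}\kappa.
\end{equation}

Let $I$ be a closed arc around $1$, of measure $|I|>0$, on which $J$ is positive definite. On $I$ the map $\widetilde M$ is smooth, with values in $\mathrm{U}(3)$. Let a prime denote the derivative along $I$, and put $b(M)=\widetilde M'\widetilde M^{-1}$. Then
$$b(M_1M_2)=b(M_1)+\widetilde M_1\,b(M_2)\,\widetilde M_1^{-1}.$$
So $b$ is a cocycle for the orthogonal representation of $\mathcal{U}$ by conjugation on $L^2(I,\mathfrak{u}(3))$, where $\mathfrak{u}(3)$ has the Hilbert--Schmidt norm. Therefore
$$\psi_2(M)=\int_I\|\widetilde M'\|_{\mathrm{HS}}^2$$
is conditionally negative definite.

We claim that $\psi_1+\psi_2$ is proper. Suppose that it is at most $R$ on an infinite set. By the Cauchy--Schwarz inequality, the corresponding maps $\widetilde M\colon I\to\mathrm{U}(3)$ are equicontinuous. The matrices $|J|^{\pm1/2}$ are bounded on $I$. So, by the Arzel\`a--Ascoli theorem, for each $\delta\in(0,1)$ our set contains two distinct elements with $\|M_1-M_2\|\leq\delta$ on $I$.

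Let $f\in\Lambda$ be a non-zero entry of $M_1-M_2$. Its leading coefficient is a non-zero integer, so Jensen's formula gives $\int_{\mathbb{T}}\log|f|\geq0$. On the other hand, $|f|\leq\delta$ on $I$, and $\log|f|\leq\log2+\log^+\|M_1\|+\log^+\|M_2\|$ everywhere. By \eqref{mahler},
$$0\leq\int_{\mathbb{T}}\log|f|\leq|I|\log\delta+\log2+2R+2\int_{\mathbb{T}}\kappa.$$
This is false when $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{burau}]
We use the Hermitian form of Squier \cite{Squier}:
$$J=\begin{pmatrix}s+s^{-1}&-1&0\\-1&s+s^{-1}&-1\\0&-1&s+s^{-1}\end{pmatrix}.$$
Let $\mathbf{e}_1,\mathbf{e}_2,\mathbf{e}_3$ be the standard basis of $\Lambda^3$. After the substitution $t=s^2$ and a diagonal change of basis, the reduced Burau representation sends the $i$-th Artin generator to
$$\mathbf{v}\longmapsto\mathbf{v}-s\,(\mathbf{e}_i^{T}J\mathbf{v})\,\mathbf{e}_i.$$
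This map has determinant $-s^2$. It preserves $J$ on $\mathbb{T}$, because $\mathbf{e}_i^TJ\mathbf{e}_i=s+s^{-1}$. The matrix $J(1)$ is the Cartan matrix of type $A_3$, which is positive definite. So Proposition \ref{unitary} applies. The unreduced Burau representation has the same kernel, since over $\mathbb{Q}(t)$ it is the sum of the reduced one and the trivial one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ranktwo}]
By Theorem \ref{burau} and the assumption, $B_4$ is a-T-menable. Proposition \ref{quotient}, with $G=N=B_4$, shows that the quotient of $B_4$ by its centre is a-T-menable. This quotient is a subgroup of index two in $\Aut(\F{2})$ \cite{DFG}. Hence $\Aut(\F{2})$ is a-T-menable, and Lemma \ref{embed} gives the remaining assertion.
\end{proof}

\begin{remark}\label{three}
By Theorem \ref{general}(1), the groups $\F{3}\rtimes\F{k}$ are all a-T-menable if and only if $\Aut(\F{3})$ is. We do not know whether this holds. The argument of this section also does not reach the braid groups $B_n$ with $n\geq5$: in dimension at least four, a Hermitian form can have a unitary group of higher rank.
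\end{remark}

\end{document}
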